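# Homogenization and relaxation of orientation-preserving elastic energies in dimensions two and three

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the Braides–Müller formula gives the Γ-limit of periodic hyperelastic energies that are finite exactly on $\{\det F>0\}$ and blow up as $\det F\to0$. The result holds in dimensions two and three, at arbitrary strains, under growth conditions alone. For the same class we obtain the relaxation formula and show that $W^{1,p}$-quasiconvexity is equivalent to weak lower semicontinuity. The main tool is a cut-off theorem that imposes affine boundary values while controlling the singular energy.

## 1. Results

Let $d\in\{2,3\}$, with $p\ge2$ if $d=2$ and $p>3$ if $d=3$. Fix a growth function $\Phi:\mathbb R^{d\times d}\to[1,\infty]$ with the following properties, for some constants $C,m$.

* **(A1)** $\Phi$ is a lower semicontinuous convex function of the minors, and $\Phi(F)<\infty$ if and only if $\det F>0$.
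* **(A2)** $\Phi(G_1FG_2)\le CL^m\Phi(F)$ whenever $\det G_i>0$ and $|G_i^{\pm1}|\le L$.
* **(A3)** $|F|^p\le C\Phi(F)$. If $d=3$, also $|\operatorname{cof}F|^2/\det F\le C\Phi(F)$ for $\det F>0$.

The main examples are
$$
\begin{aligned}
d=2:&\quad \Phi=1+|F|^p+\theta(\det F),\\
d=3:&\quad \Phi=1+|F|^p+|\operatorname{cof}F|^r+(\det F)^{-s},\qquad r,s>0,\quad \tfrac2r+\tfrac1s\le1 .
\end{aligned}
$$
Here $\theta:(0,\infty)\to[0,\infty)$ is convex, $\theta(0+)=\infty$, and $\theta(2t)+\theta(t/2)\le C(1+\theta(t))$.

The first class contains planar compressible neo-Hookean materials with a logarithmic barrier. The second consists of Ogden-type growths, and covers $|F|^p+(\det F)^{-s}$ when $4/p+1/s\le1$. The cofactor condition in (A3) is weaker than the condition $|F^{-1}|^q\det F\le C\Phi(F)$, $q>3$, behind Ball's homeomorphism theorem [B1].

Let $W(x,F)$ be Borel and $\mathbb Z^d$-periodic in $x$, with
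$$C^{-1}\Phi(F)-C\le W(x,F)\le C\Phi(F).\tag{1}$$
For a bounded Lipschitz domain $\Omega$ and $u\in W^{1,p}(\Omega;\mathbb R^d)$ put
$$I_\varepsilon(u)=\int_\Omega W(x/\varepsilon,Du)\,dx,\qquad I_{\rm hom}(u)=\int_\Omega W_{\rm hom}(Du)\,dx,$$
where
$$W_{\rm hom}(F)=\inf_{k\in\mathbb N}\ \inf_{\varphi\in W_0^{1,p}((0,k)^d;\mathbb R^d)}k^{-d}\int_{(0,k)^d}W(x,F+D\varphi)\,dx .$$
Extend both functionals by $+\infty$ to $L^1(\Omega;\mathbb R^d)$.

**Theorem 1 (homogenization).** The functionals $I_\varepsilon$ Γ-converge in $L^1$ to $I_{\rm hom}$. The integrand $W_{\rm hom}$ satisfies (1) and is locally Lipschitz on $\{\det F>0\}$. If $I_{\rm hom}(u)<\infty$, there is a recovery sequence with $u_\varepsilon=u$ near $\partial\Omega$ such that almost every point has equally many preimages under $u_\varepsilon$ and $u$.

Recovery sequences thus respect Dirichlet conditions and non-interpenetration.

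**Corollary 2 (relaxation and existence).** Let $W=W(F)$ satisfy (1), and let $I(u)=\int_\Omega W(Du)$. The lower semicontinuous envelope of $I$ is $\int_\Omega W^{\rm qc}(Du)$, where
$$W^{\rm qc}(F)=\inf_{\varphi\in W^{1,p}_0((0,1)^d;\mathbb R^d)}\int_{(0,1)^d}W(F+D\varphi)\,dx.$$
Hence $I$ is sequentially weakly lower semicontinuous on $W^{1,p}$ if and only if $W$ is $W^{1,p}$-quasiconvex, that is, $W=W^{\rm qc}$. In that case $I$ attains its minimum on every Dirichlet class containing a map of finite energy.

Both statements follow from the next theorem. Write $Q_r=(-r,r)^d$, and $B_r$ for the open ball of radius $r$ about $0$.

**Theorem 3 (cut-off).** There are $c_0,C_0>0$, depending only on $d$, with the following property. Let $\delta\le c_0$ be a power of $2$. Let $h\in W^{1,p}(Q_2;\mathbb R^d)$ satisfy
$$\sup|h-\mathrm{id}|\le c_0\delta,\qquad \int_K\Phi(Dh)\le M|K|$$
for all dyadic cubes $K\subset\overline{Q_2}$ of side $\delta$. Put $N_\delta=Q_{1+C_0\delta}\setminus Q_{1-C_0\delta}$. Then there is $v\in W^{1,p}(Q_2;\mathbb R^d)$ with
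$$v=\mathrm{id}\ \text{ on }\partial Q_1,\qquad v=h\ \text{ outside }N_\delta,\qquad \int_{N_\delta}\Phi(Dv)\le C(M,\Phi)\,\delta .$$

### Previous results

Braides [Bra] and Müller [Mü] proved the homogenization formula under $p$-growth, which excludes determinant constraints. Motivated by hyperelasticity, Anza Hafsa and Mandallena [AM] treated unbounded integrands with convex growth. Their result was extended in [AMZ] and [DG]. These theorems require a convex effective domain, so they cannot treat $\{\det F>0\}$.

For determinant constraints, Neukamm and Schäffner [NS] obtained homogenization results at small loads. Ruf and Schäffner [RS] proved a Γ-limsup inequality for incompressible materials. They note that no Γ-convergence result was available for energies that blow up as $\det F\to0$.

Existence of minimizers for quasiconvex energies with this blow-up is Problem 1 in Ball's list [B2]. Ball and Murat [BM] showed that $W^{1,p}$-quasiconvexity is necessary for lower semicontinuity. Conti and Dolzmann [CD] identified the relaxation when the quasiconvex envelope is polyconvex. Astala, Faraco, Guerra, Koski and Kristensen [AFGKK] proved planar lower semicontinuity under a strengthened condition, principal quasiconvexity. Orientation-preserving boundary corrections were known for planar maps that are uniformly bi-Lipschitz [BKr] or uniformly quasiconformal [BKa]. For $p<d$, positive determinants can be restored by convex integration [KRW].

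### Scope

The test maps in Corollary 2 are Sobolev maps, as in [BM]. We do not prove that Lipschitz test maps give the same infimum. So Ball's problem is answered here for the growth (1) and for the Ball–Murat notion of quasiconvexity. We do not treat incompressibility or $d\ge4$.

### Method

Convex interpolation does not preserve the sign of the determinant, so we use only compositions. In the spirit of Kirby's torus trick [Ki] and Sullivan's hyperbolic version [Su], we lift $h$ through an immersion of the skeleton of a Whitney decomposition. This leaves a hole in each Whitney cube.

We fill each hole by collapsing a nested sequence of balls to a point, as in Brown's proof of the Schoenflies theorem [Bro]. The $k$-th stage has distortion $\exp(Ck^\gamma)$ but is compressed by a factor $\exp(-ck^{\gamma+1})$, so the energies are summable. In dimension three, the distortion bound requires a quantitative form of Alexander's theorem.

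## 2. Quoted results

**(F1) Sobolev maps** ([FG, Ch. 5], [HK, Ch. 2]). Let $u\in W^{1,p}_{\rm loc}$ with $\det Du>0$ a.e. Then $u$ is continuous, images and preimages of null sets are null, and the area formula holds. For relatively compact open $O$ and a.e. $y\notin u(\partial O)$, the degree $\deg(u,O,y)$ is the number of preimages of $y$ in $O$.

On compact subsets, $u$ has modulus of continuity $C\|Du\|_p\,t^{1-3/p}$ if $d=3$, and $C\|Du\|_2\,|\log t|^{-1/2}$ for small $t$ if $d=2$.

Since preimages of null sets are null, the chain rule applies to compositions of $u$ with locally bi-Lipschitz maps on either side.

**(F2) Planar extension** [Ko, Thm. 1.1]. An $L$-bi-Lipschitz embedding of the unit circle in $\mathbb R^2$ extends to a $CL^3$-bi-Lipschitz homeomorphism of $\mathbb R^2$.

**(F3) Alexander's theorem** [Mo, §17]. A polyhedral 2-sphere in $\mathbb R^3$ is mapped onto the boundary of a tetrahedron by a compactly supported piecewise linear (PL) homeomorphism of $\mathbb R^3$.

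**(F4) Sphere theorem** (Papakyriakopoulos, Whitehead, Epstein; see [He, Ch. 4, p. 54]). Let $V\subset\mathbb R^3$ be open and connected, and let $\mathcal N\subset\pi_2(V)$ be a $\pi_1$-invariant subgroup. Let $f:\mathbb S^2\to V$ be a PL general position map with $[f]\notin\mathcal N$, and let $V'$ be a neighbourhood of its self-intersection set. Then $f(\mathbb S^2)\cup V'$ contains an embedded PL sphere whose class is not in $\mathcal N$. (The projective plane alternative in [He] cannot occur in $\mathbb R^3$.)

**(F5) Immersions** (Smale, Hirsch, Gromov; see [EM, §7.2]). Let $K\subset\mathbb R^d$ be a compact polyhedron of dimension less than $d$, and let $K_0$ be a subpolyhedron. Let $\iota_0$ be a smooth immersion of a neighbourhood of $K_0$ into $\mathbb R^d$. Let $G:K\to GL(d)$ be continuous, with $G=D\iota_0$ on $K_0$. Then there is an immersion $\iota$ of a neighbourhood of $K$, equal to $\iota_0$ near $K_0$, with $D\iota|_K$ homotopic to $G$ relative to $K_0$.

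## 3. A quantitative Alexander theorem

In this section constants are absolute and $N\ge2$. Give $\mathbb S^3=\mathbb R^3\cup\{\infty\}$ the chordal metric. For a 2-sphere $S\subset\mathbb S^3$, let $\Lambda(S)$ be the least bi-Lipschitz constant of a homeomorphism of $\mathbb S^3$ that maps $S$ onto the equator.

By the formula for the chordal metric, an $L$-bi-Lipschitz homeomorphism $\Psi$ of Euclidean space with $|\Psi(0)|\le L$ is chordally $(2L)^C$-bi-Lipschitz. Consequently, an $L$-bi-Lipschitz circle in $\mathbb S^2$ is mapped onto a great circle by a $(2L)^C$-bi-Lipschitz homeomorphism of $\mathbb S^2$. Indeed, the curve has length at most $CL$, so it omits a cap of radius $c/L$. Project stereographically from the centre of this cap and apply (F2).

**Lemma 4.** Let $D_0,D_1,D_2\subset B_5$ be discs made of squares of a cubical grid of mesh $1/N$. Suppose that any two meet exactly in their common boundary $c$. Then
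$$\Lambda(D_1\cup D_2)\le\Lambda(D_1\cup D_0)\,\bigl(N\Lambda(D_0\cup D_2)\bigr)^C .$$

*Proof.* For $x\in D_1$,
$$\operatorname{dist}(x,c)\le CN\operatorname{dist}(x,D_0\cup D_2).\tag2$$
This is clear if the distance on the right is at least $1/N$. Otherwise, a square of $D_1$ containing $x$ meets a square of $D_0\cup D_2$ containing a nearest point. That point then lies in both squares, hence in $c$.

Put $L=N\Lambda(D_0\cup D_2)$. Map $D_0\cup D_2$ onto the equator, and straighten the image of $c$ within the equator as above. Extend the straightening homogeneously to $\mathbb R^3$ and take its product with $\mathrm{id}_{\mathbb R}$, which gives a map of $\mathbb S^3$.

We obtain $L^C$-bi-Lipschitz coordinates $(z,\rho e^{i\vartheta})\in\mathbb S^3\subset\mathbb C^2$ in which
$$c=\{\rho=0\},\qquad D_0=\{\vartheta=0\},\qquad D_2=\{\vartheta=\pi\}.$$
By (2), $|\sin\vartheta|\ge a:=L^{-C}$ on the connected set $D_1\setminus c$. After a reflection, $\vartheta\in[-\pi+a,-a]$ there.

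Apply to $\vartheta$ a $C/a$-bi-Lipschitz circle homeomorphism that fixes this interval and sends $0$ to $\pi$. The resulting map of $\mathbb S^3$ is $C/a$-bi-Lipschitz, fixes $D_1$, and sends $D_0$ onto $D_2$. ∎

**Proposition 5.** Let $S'\subset B_4$ be a 2-sphere made of squares of a grid of mesh $1/N$. There is a polyhedral sphere $S$ that encloses $S'$, lies within distance $1/N$ of $S'$, and satisfies $\Lambda(S)\le\exp(N^C)$.

*Proof.* We follow Alexander's slicing argument and keep track of the constants.

**Step 1: general position.** By (F3), $S'$ bounds a ball, which consists of at most $CN^3$ grid cubes. Enlarge the $i$-th cube by $t_i$ on every side. Choose the $t_i\in(0,1/(2N))$ distinct and rational, with a common denominator at most $N^C$. Call the enlarged cubes *boxes*, and let $X$ be their union.

No two boxes have coplanar faces. A family of boxes has a common point exactly when the original cubes do. So each box meets at most 26 others, and $X$ is contractible by the nerve theorem.

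At a point of $\partial X$, different boxes impose inequalities on disjoint sets of coordinates. After reflections, $X$ is therefore locally a PL epigraph in the direction $(1,1,1)$. Thus $X$ is a compact contractible 3-manifold, and $S=\partial X$ is a sphere.

**Step 2: cutting.** Call the heights of the horizontal faces of the boxes *levels*. Put a horizontal cutting plane midway between each two consecutive levels. These planes meet $S$ in at most $N^C$ disjoint circles, which divide $S$ into *pieces*.

Give each circle $c$ a number $g(c)>0$, smaller than the distance from the cutting planes to the levels. Choose these numbers distinct, with $g(c)>g(c')$ whenever $c'$ encloses $c$ in the same plane. All these data can be placed on a grid of mesh at least $N^{-C}$.

Let $T$ be a connected union of pieces. At each boundary circle $c$ of $T$, remove from $T$ the adjacent vertical annulus of height $g(c)$ and attach a horizontal disc. Call the result $S_T$. Say that $T$ is *admissible* if $S_T$ is an embedded sphere and no boundary circle of $T$ encloses an interior circle of $T$ in the same plane. The whole of $S$ is admissible.

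Suppose that $T$ is admissible and has more than one piece. Choose a circle $c$ that is innermost among the interior circles of $T$ in its plane. It divides $T$ into $T_1$ and $T_2$. Let $\Pi$ be the prism over the disc bounded by $c$, extending $g(c)$ above and below the plane.

The sphere $S_T$ meets $\Pi$ exactly in the lateral surface of $\Pi$. Indeed, the circles of $T$ enclosed by $c$ are boundary circles with larger $g$, and no boundary circle encloses $c$. It follows that $T_1$ and $T_2$ are admissible. Apply Lemma 4 twice, first across $\partial\Pi$ and then across $S_{T_2}$:
$$\Lambda(S_T)\le\Lambda(S_{T_1})\bigl(N\Lambda(\partial\Pi)\Lambda(S_{T_2})\bigr)^C.\tag3$$
The same holds with the indices exchanged. Moreover $\Lambda(\partial\Pi)\le N^C$, by (F2) in the horizontal variables and an affine change of height.

**Step 3: single pieces.** We claim that $\Lambda(S_T)\le N^C$ if $T$ is a single admissible piece.

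The slab containing $T$ contains one level, which belongs to a horizontal face $R$ of one box. Project to the horizontal plane. The sections of $X$ on the two sides of this level are $Y$ and $Y\cup R$, where $Y$ is a union of squares in general position. If $T$ lies over a component of $\partial Y$ that misses $R$, then $S_T$ bounds a prism and we are done.

Otherwise, subdivide $R$ by the lines containing the sides of the at most 26 squares of $Y$ that meet it. Let $\Gamma$ be the union of the edges of this subdivision and the components of $\partial Y$ that meet $R$. Outside $R$, the graph $\Gamma$ consists of boundedly many disjoint arcs with distinct endpoints on $\partial R$. So its faces are bounded by Jordan curves. Up to homeomorphisms of the plane, $\Gamma$ belongs to a fixed finite list of polygonal graphs.

Map $\Gamma$ onto its model with constant speed on each edge. This map is $N^C$-bi-Lipschitz. Extend it over each face, including the unbounded one, by (F2). We obtain an $N^C$-bi-Lipschitz homeomorphism of the plane.

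The horizontal parts of $S_T$ are unions of faces of $\Gamma$, at boundedly many heights. Its vertical parts lie over edges of $\Gamma$ and end at these heights. Send the heights to consecutive integers by an $N^C$-bi-Lipschitz map of $\mathbb R$. The product of the two maps sends $S_T$ onto one of a fixed finite list of polyhedral spheres. The claim follows from (F3).

**Step 4: recursion.** Put $\lambda(T)=\log\Lambda(S_T)/\log N$. In Step 2, number the parts so that their numbers of pieces satisfy $k_2\le k_1$. By (3),
$$\lambda(T)\le\lambda(T_1)+C_1(\lambda(T_2)+1).$$
By Step 3, $\lambda\le C_2$ for single pieces. We may assume $C_1,C_2\ge1$. For $b=2C_1$ we have $k_1^b+bk_2^b\le(k_1+k_2)^b$. Induction now gives $\lambda(T)\le C_2k^b$ when $T$ has $k$ pieces. Take $T=S$ and $k\le N^C$. ∎

## 4. Separating balls

In Sections 4 and 5, let $A=\{1<|x|<5\}$, and let $h\in W^{1,p}(A;\mathbb R^d)$ satisfy
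$$\sup_A|h-\mathrm{id}|\le\tfrac1{10},\qquad\int_A\Phi(Dh)\le E.\tag4$$
Constants may depend on $E$, $\Phi$ and $p$. The map $h$ need not be injective.

**Lemma 6.** There is $\kappa\ge4$, depending only on $d$ and $p$, such that the following holds. For $2<a<b\le3$ there is an open set $U$ with $\overline{B_{3/2}}\subset U\Subset B_4$ and
$$|h|<b\ \text{ on }\overline U\cap A,\qquad |h|>a\ \text{ on }A\setminus U.$$
Moreover, $\overline U$ is the image of $\overline{B_1}$ under an $\exp(C(b-a)^{-\kappa})$-bi-Lipschitz map taking $B_1$ onto $U$.

*Proof.* Put $w=b-a$. Choose an integer $n\ge100$ such that $|h(x)-h(x')|<w/3$ whenever $3/2\le|x|,|x'|\le4$ and $|x-x'|\le10/n$. By (F1) we can take $n\le\exp(Cw^{-2})$ if $d=2$, and $n\le Cw^{-p/(p-3)}$ if $d=3$.

For $t$ in the middle third of $(a,b)$, let $Z_t=\{|h|=t\}$. This is a compact subset of $\{1.9\le|x|\le3.1\}$.

**Step 1: reduction.** It suffices to find such a $t$ and a sphere $S$ (a circle if $d=2$) that lies within $10/n$ of $Z_t$, encloses $0$, and bounds a ball $U$ with the stated bi-Lipschitz bound.

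To see this, let $a'$ and $b'$ be the minimum and maximum of $|h|$ on $S$. Then $a<a'\le b'<b$. The open set $O=\{x\in A\setminus\overline U:|h(x)|<a'\}$ is relatively compact in $A$, and $h(\partial O)\subset\partial B_{a'}$. Since $0\notin h(A)$, the degree $\deg(h,O,\cdot)$ vanishes on $B_{a'}\supset h(O)$. By (F1), $O$ is null, hence empty.

Likewise $\{x\in A\cap U:|h(x)|>b'\}$ is empty, because the corresponding degree vanishes outside $\overline{B_{b'}}$.

**Step 2: the case $d=2$.** The set $Z_t$ separates $0$ from $\infty$. So does the union of the closed squares of a grid of mesh $1/n$ that meet $Z_t$. The boundary of this union contains a simple closed grid curve around $0$. This curve is an $n^C$-bi-Lipschitz circle, and (F2) applies.

From now on $d=3$.

**Step 3: a singular sphere of controlled area.** By (4) and (F1), a.e. $y$ with $2<|y|<3$ has exactly one preimage $g(y)$. For a test function $\varphi$ on this shell, the area formula and the Piola identity give
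$$\int g_i\,\partial_j\varphi\,dy=\int x_i\sum_k(\operatorname{cof}Dh)_{jk}\,\partial_k(\varphi\circ h)\,dx=-\int(\operatorname{cof}Dh)_{ji}\,\varphi\circ h\,dx .$$
Hence $Dg=(Dh)^{-1}\circ g$ weakly. By (A3),
$$\int|Dg|^2\,dy\le\int_A\frac{|\operatorname{cof}Dh|^2}{\det Dh}\,dx\le C.$$
Choose $t$ so that $g|_{\partial B_t}$ lies in $W^{1,2}$ with Dirichlet integral at most $C/w$, and $h(g(y))=y$ a.e. on $\partial B_t$.

Mollify $g$ on $\partial B_t$, as in [SU]. By the two-dimensional Poincaré inequality, the squared distance of the mollified map from $Z_t$ is bounded by a constant times the Dirichlet integral over a small cap. It therefore tends to zero uniformly. The mollified maps have area at most $C/w$. They have degree one about $0$, since $|g(y)-y|\le1/10$.

Interpolate on a fine triangulation and perturb the vertices. This gives a PL general position map $f:\mathbb S^2\to\mathbb R^3$ of area at most $C/w$ and degree one about $0$, with image within $1/n$ of $Z_t$.

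**Step 4: an embedded sphere with few crossings.** Average over translations of the grid of mesh $1/n$. For some translation, the grid lines meet $f(\mathbb S^2)$ transversally in at most $J\le Cn^2/w$ points. We may also assume that the lines miss the one-dimensional self-intersection set, and that no grid vertex lies on $f(\mathbb S^2)$.

Let $V$ be the component of the open $2/n$-neighbourhood of $Z_t$ that contains $f(\mathbb S^2)$. Apply (F4), with $\mathcal N$ the kernel of $\pi_2(V)\to H_2(\mathbb R^3\setminus\{0\})$ and with $\overline{V'}$ disjoint from the grid lines. We obtain an embedded PL sphere $S_0\subset V$ that encloses $0$ and crosses the grid lines at most $J$ times. Perturb it to be transverse to the grid squares.

**Step 5: a cubical sphere.** We rebuild $S_0$ in the manner of normal surface theory. Let $G$ be the union of the arcs in which $S_0$ meets the grid squares. Closed curves inside a square are discarded. For each grid cube $K$, the set $G\cap\partial K$ is a disjoint union of circles.

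Attaching an annulus to $G$ along each of these circles, for every $K$, produces a neighbourhood of $G$ in $S_0$. This is a planar surface. Attaching discs instead therefore produces a disjoint union of spheres.

We realize this union on a grid that is $O(J)$ times finer. Lengths below are in units of $1/n$.

* On each edge, move the crossing points to distinct fine grid points in the middle third, keeping their order.
* In each square, an arc determines the interval of the boundary between its endpoints that avoids a fixed corner. These intervals are nested or disjoint. Give them distinct depths in $(1/4,1/3)$, increasing with inclusion. Replace the arc by two segments perpendicular to the boundary, running to that depth. Join them along the concentric square at that depth, parallel to the interval.
* In each cube $K$, each resulting circle $c\subset\partial K$ bounds a disc $D\subset\partial K$ that avoids a fixed corner. Give these discs distinct depths $s(c)\in(0,1/4)$, increasing with inclusion. Let $\pi_s$ be the nearest-point projection onto the concentric cube at depth $s$. Span $c$ by
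$$\pi_{s(c)}(D)\cup\bigcup_{0\le s\le s(c)}\pi_s(c).$$

Within distance $1/4$ of the edges of $K$, the circles run perpendicular to those edges. So the spanning sets are disjoint embedded discs made of fine grid squares.

The new surface lies in grid cubes that meet $S_0$, and crosses each grid edge as often as $S_0$ does. It therefore crosses an edge path from a vertex in $B_1$ to infinity an odd number of times. One of its components is thus a cubical sphere enclosing $0$, on a grid of mesh $1/N$ with $N\le CnJ$. This bound is polynomial in $1/w$. Proposition 5 gives the sphere required in Step 1. ∎

## 5. Filling a hole

**Proposition 7.** Under (4), there is a continuous $H\in W^{1,p}(B_5;\mathbb R^d)$ with $H=h$ on $\{4<|x|<5\}$, $|H|\le6$, and
$$\int_{B_5}\Phi(DH)\le C(E,\Phi).$$

*Proof.* Apply Lemma 6 with
$$a_k=2+\frac1{2k},\qquad b_k=2+\frac1{2k-1}\qquad(k\ge1).$$
We get sets $U_k$ and $L_k$-bi-Lipschitz maps $\psi_k:\overline{B_1}\to\overline{U_k}$, with $L_k\le\exp(Ck^\kappa)$.

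Since $a_k-b_{k+1}\ge1/(6k^2)$, we have $\overline{U_{k+1}}\subset U_k$. By (F1), $\operatorname{dist}(U_{k+1},\partial U_k)\ge\exp(-Ck^4)$. Hence $\psi_k^{-1}(U_{k+1})\subset B_{1-s_k}$, with $s_k=\exp(-Ck^\kappa)$. Put
$$\gamma=\kappa+1,\qquad\lambda_k=\exp(-k^\gamma),\qquad r_k=\lambda_1\cdots\lambda_{k-1},\qquad r_1=1 .$$

**Collapse of the source.** Let $\rho_k$ be the radial homeomorphism of $\overline{B_1}$ that equals $\lambda_kx$ on $B_{1-s_k}$, fixes $\partial B_1$, and is affine in the radius in between. Let $\sigma_k=\psi_k\rho_k\psi_k^{-1}$ on $U_k$, and let $\sigma_k=\mathrm{id}$ elsewhere.

The map $\sigma_k$ preserves orientation, maps $U_k$ onto itself, and is $\exp(Ck^\gamma)$-bi-Lipschitz. On $U_{k+1}$ it multiplies distances by $\lambda_k$, up to a factor $L_k^2$.

Set $\alpha_k=\sigma_1\circ\dots\circ\sigma_k$. Since $\prod_{j<k}L_j^2\le\exp(Ck^\gamma)$,
$$\alpha_k\text{ multiplies distances in }U_k\text{ by }r_k,\text{ up to a factor }\exp(Ck^\gamma).\tag5$$
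Also $\alpha_{k+1}=\alpha_k$ outside $U_{k+1}$. The sets $V_k=\alpha_k(U_k)$ satisfy $\overline{V_{k+1}}\subset V_k$, and by (5) they shrink to a point $x_*$.

Let $K=\bigcap_kU_k$. The maps $\alpha_k$ stabilize off $K$ to a locally bi-Lipschitz homeomorphism
$$\alpha:B_5\setminus K\to B_5\setminus\{x_*\}.$$
It is the identity outside $U_1$. Note that $B_5\setminus K\subset A$, and that $|h|>2$ on this set.

**Collapse of the target.** Let $\beta:\{|y|>2\}\to\mathbb R^d\setminus\{0\}$ be the radial map that is the identity for $|y|\ge3$, sends radius $b_k$ to radius $3r_k$, and is affine in the radius in between. For $b_{k+2}\le|y|\le b_k$, the singular values of $D\beta$ equal $r_k$ up to a factor $\exp(Ck^\gamma)$. This range contains $h(U_k\setminus U_{k+1})$.

**The filling.** Define
$$H=\beta\circ h\circ\alpha^{-1},\qquad H(x_*)=0.$$
The map $H$ is continuous, because $|H|\le3r_k$ on $V_k$. It equals $h$ for $|x|>4$. For a.e. $x\in U_k\setminus U_{k+1}$,
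$$DH(\alpha(x))=\frac{D\beta(h(x))}{r_k}\;Dh(x)\;\Bigl(\frac{D\alpha(x)}{r_k}\Bigr)^{-1}.$$
By (A2), (5) and a change of variables,
$$\int_{V_k\setminus V_{k+1}}\Phi(DH)\le r_k^d\exp(Ck^\gamma)\,E .$$
Since $r_k\le\exp\bigl(-(k-1)^{\gamma+1}/(\gamma+1)\bigr)$, these bounds are summable. Outside $U_1$ we have $|h|>5/2$, so the energy there is at most $CE$.

Finally, $DH\in L^p$ by (A3), and the point $x_*$ is removable. ∎

## 6. Proof of the cut-off theorem

Let $\Sigma=\partial Q_1$. Consider the maximal closed dyadic cubes $P$ whose side satisfies $\ell_P\le\min\{\delta,\operatorname{dist}(P,\Sigma)\}$. They form a locally finite tiling of $\mathbb R^d\setminus\Sigma$, and touching cubes have comparable sides.

Call $P$ *ordinary* if $P$ and all cubes touching it have side $\delta$. All other cubes lie within $C\delta$ of $\Sigma$.

**Lemma 8.** There are $\tau\in(0,1/4)$ and $L$, depending only on $d$, and an orientation-preserving immersion
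$$\iota:\bigcup_P\{x:\operatorname{dist}(x,\partial P)<2\tau\ell_P\}\to\mathbb R^d$$
such that, whenever $\operatorname{dist}(x,\partial P)<\tau\ell_P$:

1. $(\ell_P/\delta)\,\iota$ is $L$-bi-Lipschitz on $B(x,\tau\ell_P)$;
2. $|\iota(x)-x|\le L\delta$;
3. $\iota=\mathrm{id}$ on $B(x,\tau\ell_P)$ if $P$ is ordinary.

*Proof.* The skeleton $\bigcup_P\partial P$ is a cell complex of dimension $d-1$. The open cell through $x$ is the relatively open face containing $x$ of a smallest cube that contains $x$.

For a vertex $a$, let $\ell_a$ be the smallest side of a cube containing $a$. Near $a$ put
$$\iota(x)=\delta\lfloor a/\delta\rfloor+\frac\delta{\ell_a}(x-a),$$
with the integer part taken in each coordinate. At the vertices on an ordinary cube, this is the identity.

Extend $\iota$ along each edge by (F5), taking for $G$ a path of positive multiples of the identity matrix. If $d=3$, the loop $D\iota$ around each 2-cell is then null-homotopic, so (F5) extends $\iota$ along that cell too. Whenever the germs at all vertices of a cell are the same affine map, use that map as the extension.

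It remains to make these choices uniformly. Rescale so that $\delta=1$. Identify two closed cells, with their subdivided boundaries and their vertex germs, if they differ by a translation and dilation of the source and a translation of the target. There are only finitely many classes, independently of $\delta$. Indeed, touching cubes have comparable dyadic sides, and $\lfloor a\rfloor-\lfloor a'\rfloor\in\{-1,0,1\}^d$ for vertices $a,a'$ of one cell. By induction on the dimension, choose one extension for each class.

Up to the same identifications, there are then finitely many germs along the sets $\partial P$, and finitely many along $\partial P\cup\partial P'$ for touching cubes. Fix a representative of each germ of the first kind. By finiteness, for one small $\tau$ these representatives agree on the overlaps of the stated neighbourhoods and satisfy 1–3. ∎

*Proof of Theorem 3.* **Lifting.** Let $P$ be a cube that is not ordinary, and let $\operatorname{dist}(x,\partial P)<\tau\ell_P$. The set $\iota(B(x,\tau\ell_P))$ contains $B(\iota(x),\tau\delta/L)$. It lies in $Q_2$ if $c_0$ is small.

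For small $c_0$ there is therefore a unique point $v_0(x)\in B(x,\tau\ell_P)$ with
$$\iota(v_0(x))=h(\iota(x)),$$
and it satisfies $|v_0(x)-x|\le Lc_0\ell_P$. By uniqueness, and because touching cubes are comparable, $v_0(x)$ does not depend on the choice of $P$. For the same reason, $v_0=h$ where it is defined near the boundary of an ordinary cube.

Locally $v_0=\iota^{-1}\circ h\circ\iota$. The scale factors $\delta/\ell_P$ cancel in its derivative, so (A2) gives
$$\Phi(Dv_0)\le C\,\Phi(Dh)\circ\iota .$$
Cover the $\tau\ell_P$-neighbourhood of $\partial P$ by boundedly many balls as in Lemma 8. Each is mapped injectively, with Jacobian comparable to $(\delta/\ell_P)^d$, into boundedly many dyadic cubes of side $\delta$. Hence
$$\int_{\{\operatorname{dist}(\cdot,\partial P)<\tau\ell_P\}}\Phi(Dv_0)\le CM|P|.$$

**Filling.** Rescale $P$ to unit size. Conjugate $v_0$ by a fixed orientation-preserving bi-Lipschitz map of $\mathbb R^d$ that takes the open cube onto $B_5$ and its inner collar of width $\tau$ onto $A$. For small $c_0$, the result satisfies (4) with $E=CM$.

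Apply Proposition 7 and conjugate back. We obtain a map $v$ on $P$ that equals $v_0$ near $\partial P$, with
$$\sup_P|v-\mathrm{id}|\le C\ell_P,\qquad\int_P\Phi(Dv)\le C(M,\Phi)|P|.\tag6$$

Put $v=h$ on the ordinary cubes and $v=\mathrm{id}$ on $\Sigma$. Then $v\in W^{1,p}_{\rm loc}(Q_2\setminus\Sigma)$, and by (6) it is continuous across $\Sigma$.

Choose $C_0$ so that the interior of $N_\delta$ contains all cubes that are not ordinary, and decrease $c_0$ so that $C_0c_0<1/2$. Summing (6), and using the hypothesis on the ordinary cubes, gives $\int_{N_\delta}\Phi(Dv)\le C(M,\Phi)\delta$. In particular $Dv\in L^p$. Since $v$ is continuous and $\Sigma$ lies in finitely many hyperplanes, $v\in W^{1,p}(Q_2)$. ∎

## 7. Proofs of Theorem 1 and Corollary 2

After adding a constant, assume $C^{-1}\Phi\le W\le C\Phi$. For a cube $Q$ put
$$m_\varepsilon(F,Q)=\inf\Bigl\{\int_QW(x/\varepsilon,Dv)\,dx:\ v\in Fx+W_0^{1,p}(Q;\mathbb R^d)\Bigr\}.$$
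If $\det F>0$, then $W(\cdot,F)$ is bounded. The subadditive theorem (see [AM, §3.2]) gives, for every axis-parallel cube $Q$,
$$\lim_{\varepsilon\to0}m_\varepsilon(F,Q)=|Q|\,W_{\rm hom}(F).\tag7$$
Periodicity is used only through (7).

### The integrand

Testing with $\varphi=0$ gives $W_{\rm hom}\le C\Phi$. Minors are null Lagrangians on $W^{1,p}$, so (A1) and Jensen's inequality give $W_{\rm hom}\ge C^{-1}\Phi$.

Let $F,F'$ be close to a given matrix of positive determinant, and put $t=C|F-F'|$ with $C$ large. Interpolate between $Fx$ and $F'x$ on $Q_{1+t}\setminus Q_1$ with a cut-off function. The gradient stays in a compact subset of $\{\det>0\}$, so
$$m_\varepsilon(F',Q_{1+t})\le m_\varepsilon(F,Q_1)+Ct.$$
By (7) and symmetry, $W_{\rm hom}$ is locally Lipschitz on $\{\det>0\}$.

### Lower bound

We use the blow-up method of [FM]. Let $u_\varepsilon\to u$ in $L^1$. Pass to a sequence along which $I_\varepsilon(u_\varepsilon)$ converges to its lower limit, which we may assume finite. Then $u\in W^{1,p}$. We may also assume that the measures $\mu_\varepsilon=W(x/\varepsilon,Du_\varepsilon)\,dx$ converge weakly-* to a measure $\mu$.

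Let $f$ be the density of the absolutely continuous part of $\mu$. It suffices to prove that $f\ge W_{\rm hom}(Du)$ a.e.

Fix a point $x_0$ at which $u$ is $L^1$-differentiable, $f$ has a Lebesgue point, and the singular part of $\mu$ has density zero. Put $F=Du(x_0)$. A diagonal argument gives $\rho_j\to0$ and $\varepsilon_j\to0$ such that, on $Q_3$,
$$w_j(y):=\frac{u_{\varepsilon_j}(x_0+\rho_jy)-u(x_0)}{\rho_j}\to Fy\quad\text{in }L^1,$$
$$\nu_j:=\rho_j^{-d}\mu_{\varepsilon_j}(x_0+\rho_j\,\cdot)\overset*\rightharpoonup f(x_0)\,dy .$$
If $\det F>0$, then by (7) we can also arrange
$$\rho_j^{-d}\,m_{\varepsilon_j}(F,x_0+Q_{\rho_j})\to|Q_1|\,W_{\rm hom}(F).$$

The $w_j$ are locally bounded in $W^{1,p}$, so their minors converge to those of $F$ as distributions. Take a test function $\zeta\ge0$ with integral one. By (A1) and Jensen's inequality,
$$\Phi(F)\le\liminf_j\int\zeta\,\Phi(Dw_j)\le Cf(x_0).$$
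Hence $\det F>0$. By the equicontinuity in (F1), $w_j\to Fy$ uniformly on $\overline{Q_2}$.

Fix a small dyadic $\delta$. For large $j$, the map $F^{-1}w_j$ satisfies the hypotheses of Theorem 3 with $M=C(F)(1+f(x_0))$. This constant does not depend on $\delta$. Let $v_j$ be the resulting map. After rescaling and adding a constant, $Fv_j|_{Q_1}$ is admissible for $m_{\varepsilon_j}(F,x_0+Q_{\rho_j})$. Therefore
$$|Q_1|\,W_{\rm hom}(F)\le\lim_j\nu_j(Q_1)+C(F,M)\delta=|Q_1|\,f(x_0)+C(F,M)\delta .$$
Let $\delta\to0$.

### Upper bound

Let $I_{\rm hom}(u)<\infty$, so that $\Phi(Du)\in L^1(\Omega)$. Fix $\eta>0$.

Let $x_0$ be a point of $L^1$-differentiability of $u$ and a Lebesgue point of $\Phi(Du)$ and $W_{\rm hom}(Du)$, such that $F=Du(x_0)$ has positive determinant. Almost every point qualifies. By (F1), as $\rho\to0$,
$$h_\rho(y):=F^{-1}\,\frac{u(x_0+\rho y)-u(x_0)}\rho\to y\quad\text{uniformly on }\overline{Q_2}.$$
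For each small dyadic $\delta$ and all sufficiently small $\rho$, Theorem 3 applies to $h_\rho$ with $M=C(F)$. Let $v$ be the resulting map.

Put $Q=x_0+Q_\rho$ and $Q'=x_0+Q_{(1+C_0\delta)\rho}$. On $Q'\setminus Q$, replace $u$ by
$$u(x_0)+\rho F\,v\bigl((x-x_0)/\rho\bigr).$$
This map equals $u$ on $\partial Q'$ and is affine with gradient $F$ on $\partial Q$. Inside $Q$, insert an almost minimizer of $m_\varepsilon(F,Q)$ plus the appropriate constant.

Choose first $\delta$ and then $\rho$ small. By (7), the resulting maps $u_\varepsilon$ satisfy
$$\limsup_{\varepsilon\to0}\int_{Q'}W(x/\varepsilon,Du_\varepsilon)\le\bigl(W_{\rm hom}(F)+C(F)\delta\bigr)|Q'|\le\int_{Q'}\bigl(W_{\rm hom}(Du)+\eta\bigr).$$

By Vitali's covering theorem, choose finitely many such cubes $Q'\Subset\Omega$, with disjoint closures and diameter less than $\eta$, so that the integral of $\Phi(Du)$ over the rest of $\Omega$ is less than $\eta$. Modify $u$ on these cubes only. Then
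$$\limsup_{\varepsilon\to0}I_\varepsilon(u_\varepsilon)\le I_{\rm hom}(u)+C\eta .$$
Poincaré's inequality on each cube gives
$$\limsup_{\varepsilon\to0}\|u_\varepsilon-u\|_{L^1}\le C\eta\,\limsup_{\varepsilon\to0}\|Du_\varepsilon-Du\|_{L^1}\le C(u)\,\eta.$$
A diagonal argument in $\eta$ yields a recovery sequence.

Each $u_\varepsilon$ equals $u$ near $\partial\Omega$ and on the boundaries of the modified cubes. So the two maps have the same degree on each cube. By (F1), almost every point has equally many preimages under both. This proves Theorem 1. ∎

*Proof of Corollary 2.* If $W$ does not depend on $x$, then $W_{\rm hom}=W^{\rm qc}$ by scaling. The Γ-limit of a constant sequence is its lower semicontinuous envelope, which gives the relaxation formula.

On sets of bounded energy, $L^1$ convergence and weak $W^{1,p}$ convergence agree. So $I$ is sequentially weakly lower semicontinuous if $W=W^{\rm qc}$. The converse follows by evaluating the relaxation formula on affine maps. Existence follows by the direct method. ∎
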